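\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\efx}{\ensuremath{\mathrm{EFX}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NW}{\operatorname{NW}}

\title{Approximate EFX with Constant Charity and Half the Nash Welfare}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An allocation that is envy-free up to any good (EFX) can always retain half
of the maximum Nash welfare if some goods may be left unallocated, and the
factor one half is optimal.  For $n$ agents with additive valuations, the
rainbow cycle method gives a $(1-\varepsilon)$-EFX allocation with this
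welfare and $O(\sqrt{n/\varepsilon})$ unallocated goods.  We remove the
dependence on $n$.  Every additive instance has a $(1-\varepsilon)$-EFX
allocation that leaves $O(\varepsilon^{-12})$ goods unallocated and retains a
$(1-\varepsilon)/2$ fraction of the maximum Nash welfare.  Earlier methods
improve an arbitrary partial EFX allocation without hurting any agent.  We
prove that every such method must sometimes leave $\Omega(\sqrt n)$ goods, and
that this obstruction disappears once a bounded number of agents have spare
bundles.
\end{abstract}

\maketitle

\section{Introduction}

A finite set of indivisible goods is to be divided among $n$ agents with
nonnegative additive valuations $v_1,\ldots,v_n$.  A partial allocation
$X=(X_1,\ldots,X_n)$ is $(1-\varepsilon)$-\efx{} if
\[
  v_i(X_i)\ge(1-\varepsilon)\,v_i(X_j\setminus\{g\})
  \qquad\text{for all $i,j$ and all $g\in X_j$}.
\]
For $\varepsilon=0$ this is the \efx{} condition of Caragiannis et
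al.~\cite{CKMPSW}.  Complete \efx{} allocations exist for two agents
\cite{PR}, for three \cite{CGM}, and, according to a recent preprint, for four
\cite{Four}.  They can fail to exist for submodular valuations \cite{NoEFX}.
The additive case is open in general, and the best known approximation factor
for complete allocations is $1/\sqrt2$ \cite{Prakash}.

One way to approach the problem is to donate some goods to \emph{charity}.
The empty allocation is \efx, so the donation has to be limited, and two
limits have been studied.  The first is on the number of donated goods.  Exact
\efx{} can be achieved by donating $n-1$ goods \cite{CKMS}, or even $n-2$
\cite{BCFF,Mahara}.  The second is on the loss in \emph{Nash welfare}
\[
  \NW(X)=\Bigl(\prod_{i=1}^n v_i(X_i)\Bigr)^{1/n}.
\]
Throughout, $X^\star$ denotes an allocation of maximum Nash welfare.
Caragiannis, Gravin and Huang \cite{CGH} showed that some partial \efx{}
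allocation has Nash welfare at least $\NW(X^\star)/2$.  The first limit does
not imply the second: donating a single good can reduce the Nash welfare to
zero.

Chaudhury, Garg, Mehlhorn, Mehta and Misra \cite{CGMMM} proved that
$(1-\varepsilon)$-\efx{} is compatible with both high Nash welfare and a
sublinear number of donated goods.  Their bound depends on the rainbow cycle
number $R(d)$, and it improved with each new estimate of that number
\cite{BBK,AACGMM,CSSS}; see Table~\ref{tab:progress}.  Sivashankar
\cite{Siv} proved $R(d)<ed$, obtained $O(\sqrt{n/\varepsilon})$ donated goods,
and observed that this reduction can give nothing smaller.  We show that the
number of donated goods need not grow with $n$ at all, while the welfare
guarantee stays essentially optimal.

\begin{theorem}\label{thm:main}
For every $\varepsilon\in(0,1/2]$, every additive instance has a partial
$(1-\varepsilon)$-\efx{} allocation $X$ with $O(\varepsilon^{-12})$
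unallocated goods and
\[
  \NW(X)\ge\frac{1-\varepsilon}{2}\,\NW(X^\star).
\]
The implied constant is absolute.
\end{theorem}

The earlier welfare guarantees come from \emph{completion}: one starts with an
efficient partial allocation and allocates more goods without hurting anyone.
We will see that this cannot always get below order $\sqrt n$.  It can,
however, under one additional hypothesis.  Say that a partial allocation $X$
has $D$ \emph{spares} if there are a set $W$ of $D$ agents and pairwise
disjoint sets $Z_t$, $t\in W$, of unallocated goods with
$v_t(Z_t)\ge v_t(X_t)$.

\begin{theorem}\label{thm:completion}
For every $\varepsilon\in(0,1/2]$ there is an integer $D=O(\varepsilon^{-9})$
with the following property.  Let $X$ be a partial \efx{} allocation with $D$
spares in which every agent has positive value.  Then there is a partial
$(1-\varepsilon)$-\efx{} allocation $Y$ with $O(\varepsilon^{-12})$
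unallocated goods such that $v_i(Y_i)\ge(1-\varepsilon)v_i(X_i)$ for every $i$.
\end{theorem}

\begin{table}[t]
  \centering
  \small
  \begin{tabular}{@{}p{0.58\textwidth}p{0.28\textwidth}@{}}
    \toprule
    Method & Unallocated goods \\
    \midrule
    $R(d)\le d^4+d$ \cite{CGMMM} & $O(n^{4/5})$ \\
    $R(d)\le d^{2+o(1)}$ \cite{BBK} & $n^{2/3+o(1)}$ \\
    $R(d)=O(d\log d)$ \cite{AACGMM,CSSS} & $O(\sqrt{n\log n})$ \\
    $R(d)<ed$ \cite{Siv} & $O(\sqrt n)$ \\
    \textbf{Spare bundles} (this paper) & $\boldsymbol{O(1)}$ \\
    \bottomrule
  \end{tabular}
  \medskip
  \caption{$(1-\varepsilon)$-\efx{} with a constant fraction of the maximum
  Nash welfare, for fixed $\varepsilon$.}
  \label{tab:progress}
\end{table}

\subsection{Our Contributions}

\begin{itemize}
\item We prove that a bounded number of spares suffices to allocate all but a
bounded number of goods, with almost no loss to any agent
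(Theorem~\ref{thm:completion}).  The proof does not use rainbow cycles.

\item We show that whenever the standard completion leaves many goods, spares
can be created at a negligible cost in Nash welfare.  This gives
Theorem~\ref{thm:main} (Section~\ref{sec:nash}).

\item We construct partial \efx{} allocations without spares for which every
value-preserving completion leaves $\sqrt{n/2}$ goods
(Theorem~\ref{thm:barrier}).  For small fixed $\varepsilon$, the bound of
\cite{Siv} is therefore optimal among all procedures that complete an
arbitrary partial allocation.
\end{itemize}

Theorem~\ref{thm:main} is an existence result, and we do not claim an
efficient algorithm for it.  In contrast with \cite{CKMS}, an agent may envy
the set of donated goods.  We have not tried to optimize the exponent $12$.

\section{From Spare Bundles to Nash Welfare}\label{sec:nash}

We use three known results.

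\begin{proposition}\label{prop:known}
\leavevmode
\begin{enumerate}
\item[(a)] \cite{CGH} For additive valuations with $\NW(X^\star)>0$, there is
a partial \efx{} allocation $Y$ with $v_i(Y_i)\ge v_i(X_i^\star)/2$ for all $i$.
\item[(b)] \cite{CKMS} Every partial \efx{} allocation can be replaced, without
decreasing any agent's value, by one in which fewer than $n$ goods are
unallocated and no agent envies the set of unallocated goods.
\item[(c)] \cite{BS} Every instance with monotone subadditive valuations has a
partial \efx{} allocation with at least half of the maximum Nash welfare.
\end{enumerate}
\end{proposition}

We also use the envy-cycle procedure of Lipton et al.~\cite{LMMS}.  It rotates
bundles along envy cycles until some bundle is unenvied, adds a good to that
bundle, and repeats.  No agent's value decreases.

We first derive Theorem~\ref{thm:main} from Theorem~\ref{thm:completion}, which
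is proved in the next two sections.  To give an agent a spare, we duplicate
her, find an \efx{} allocation of the larger instance, and leave her with the
worse of her two bundles.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are finitely many partial allocations, and the required inequalities are
closed conditions on the valuations.  We may therefore assume that all values
are positive.  If there are fewer than $n$ goods, give them to distinct agents.
Otherwise, rescale so that $v_i(X_i^\star)=1$ for all $i$.  Put
$\gamma=\varepsilon/3$, and let $D\ge1/\gamma$ be as in
Theorem~\ref{thm:completion} for the parameter $\gamma$.  Set
\[
  \kappa=\frac1{2D+1}\le\frac\gamma2,
  \qquad
  n_0=\frac D\gamma\ln\frac8{\kappa^2}=O(\varepsilon^{-11}).
\]

By Proposition~\ref{prop:known}(a,b), there is a partial \efx{} allocation $Y$
with $v_i(Y_i)\ge1/2$ for all $i$ whose set $P$ of unallocated goods is
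unenvied and has size less than $n$.  If $n\le n_0$, we are done.  As in
\cite{CGMMM}, call $g\in P$ \emph{valuable} to $i$ if
$v_i(g)>\gamma v_i(Y_i)$.  Allocating the goods that are valuable to nobody by
the envy-cycle procedure gives a $(1-\gamma)$-\efx{} allocation.  So we are
also done if at most $4D/\gamma$ goods are valuable to someone.  At most
$1/\gamma$ goods are valuable to any one agent.  We may thus assume that
$n>n_0$ and that there are $4D$ distinct agents $i$ with distinct goods
$g_i\in P$ such that $v_i(g_i)\ge\gamma/2$.

We claim that there are a set $W$ of $D$ agents and pairwise disjoint sets
$A_1,\ldots,A_n$ and $A_t'$, $t\in W$, such that
\begin{equation}\label{eq:benchmark}
  v_t(A_t)\ge\kappa\ \text{ and }\ v_t(A_t')\ge\kappa\ \text{ for }t\in W,
  \qquad
  \prod_{i\notin W}v_i(A_i)\ge(1-\gamma)^n\kappa^D.
\end{equation}
Call $i$ \emph{concentrated} if $X_i^\star$ contains a good $a_i$ with
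$v_i(a_i)\ge1-\gamma$.  If $i$ is not concentrated, then $X_i^\star$ splits into
two parts of value at least $\gamma$.  For the first part take a single good of
value at least $\gamma$ if there is one, and a minimal set of value at least
$\gamma$ otherwise.  If $D$ agents are not concentrated, splitting their
bundles and keeping the other bundles of $X^\star$ proves the claim.

Suppose that fewer than $D$ agents are not concentrated, and let $T$ be the set
of the goods $a_i$.  Then there are $2D$ distinct agents $t$ with disjoint sets
$A_t'$ that avoid $T$ and satisfy $v_t(A_t')\ge\gamma/2$.  Indeed, if $2D$ of
the goods $g_i$ lie outside $T$, use them as singletons.  If not, $Y$ allocates
at most $n-2D$ goods of $T$, so $2D$ of the bundles $Y_t$ avoid $T$, and we use
these.

The sets $A_t'$ cut each $X_i^\star$ into at most $2D+1$ pieces, counting the
piece outside all of them.  For each agent $i$ who is not concentrated, choose
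her most valuable piece and drop the set $A_t'$ that contains it, if there is
one.  Let $W$ index $D$ of the remaining sets, and put
$A_i=X_i^\star\setminus\bigcup_{t\in W}A_t'$.  Each concentrated agent keeps
value at least $1-\gamma$, and each other agent keeps at least $\kappa$.  This
proves \eqref{eq:benchmark}.

Now replace every $t\in W$ by two agents with the valuation
\[
  \widetilde v_t(S)=\frac12\min\Bigl\{\frac{v_t(S)}\kappa,1\Bigr\}
  +\frac{v_t(S)}{2v_t(\mathcal G)},
\]
where $\mathcal G$ is the set of all goods.  This valuation is subadditive and
is a strictly increasing function of $v_t(S)$.  Moreover,
$\widetilde v_t(S)\le\min\{1,v_t(S)/\kappa\}$, and $\widetilde v_t(S)\ge1/2$
whenever $v_t(S)\ge\kappa$.  By \eqref{eq:benchmark} and
Proposition~\ref{prop:known}(c), the new instance has a partial \efx{}
allocation in which the product of the $n+D$ values is at least
\[
  2^{-(n+D)}\cdot4^{-D}(1-\gamma)^n\kappa^D.
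\]
Let the agents outside $W$ keep their bundles.  For $t\in W$, let $X_t$ be the
less valuable of the two bundles of her copies and let $Z_t$ be the other.
Since $v_t$ and $\widetilde v_t$ order bundles in the same way, this defines a
partial \efx{} allocation $X$ of the original instance with $D$ spares.  Using
$\widetilde v_t(Z_t)\le1$, $v_t(X_t)\ge\kappa\widetilde v_t(X_t)$ and $n>n_0$,
we get
\[
  \NW(X)\ge\frac{1-\gamma}2\Bigl(\frac{\kappa^2}8\Bigr)^{D/n}
  \ge\frac{(1-\gamma)^2}2.
\]
Theorem~\ref{thm:completion} now gives the required allocation, because
$(1-\gamma)^3\ge1-\varepsilon$.
\end{proof}

\paragraph{How the completion works.}
We keep $n+1$ bundles for the $n$ agents, arranged so that any one of many
bundles can be the one left out.  Goods are added to the bundle that is
currently left out.  Suppose this places nearly all of them.  If some bundle
that can be left out is small, we donate it.  If all these bundles are large,
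we try to spread the extra bundle thinly over them.

Either step may be obstructed, but an obstruction involving many goods must
involve many different agents.  We turn these agents into a \emph{star}: a
family of nearly identical unallocated bundles, each wanted by a different
agent.  The star serves as the extra bundle in the next round, and each of its
agents contributes a bundle that can be left out.  The flexibility used up in
one round is thus restored for the next.

Keeping one more bundle than there are agents is familiar from fair division
with a secretive agent \cite{Woodall,ABR}.  The use of minimal envied subsets
comes from \cite{CKMS}, and the observation that an agent finds few unallocated
goods valuable comes from \cite{CGMMM}.

\section{States and Stars}\label{sec:stars}

Let $\delta=c\varepsilon$, where $c\le1/8$ is a sufficiently small absolute
constant.  Put
\begin{gather*}
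  \lambda=1+\delta,\qquad \beta=1+6\delta,\qquad \alpha=1+7\delta,\qquad
  \sigma=\delta^2/64,\\
  K=\lceil2/\delta\rceil,\qquad M=\lceil4/\sigma\rceil,\qquad C=2M,\qquad
  \eta=\delta/(4C),\\
  Q=\lceil(8C/\delta)\ln(8/\delta)\rceil,\qquad N=6KCQ,\qquad
  N'=\lceil2N+2C(1+2/\eta)\rceil,\\
  L=M(C+N')(1+2/\eta),\qquad D=2MN.
\end{gather*}
Then $N,N'=O(\delta^{-6}\log(1/\delta))$, so $D=O(\delta^{-9})$ and
$L=O(\delta^{-12})$.  Also $\sigma/\eta\ge32/\delta$.  We write $S+g$ for
$S\cup\{g\}$.

The following notions refer to a vector $u$ of positive \emph{thresholds}.  A
good $g$ is \emph{big} for $i$ if $v_i(g)>\eta u_i$.  A set $S$ is \emph{safe
for $i$} if $v_i(S)\le\alpha u_i$ and the goods of $S$ that are big for $i$ are
together worth at most $\beta u_i$ to her.  In particular, this holds if
$v_i(S)\le\beta u_i$.  A set is \emph{safe} if it is safe for every agent.  It
is \emph{admissible} if it is safe, or if it has at most $K+1$ goods and all its
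proper subsets are safe.  Safety and admissibility are preserved when we pass
to a subset or raise thresholds.

A \emph{state} with thresholds $u$ is a partial allocation $X$ with admissible
bundles and $v_i(X_i)\ge u_i$ for all $i$.  Its \emph{pool} is the set of
unallocated goods.  A \emph{star of order $k$} consists of a safe set $S$,
called its \emph{core}, together with $k$ distinct agents $i$ and admissible
sets $T_i\supseteq S$ such that
\[
  |T_i\setminus S|\le K+1\qquad\text{and}\qquad v_i(T_i)\ge\lambda u_i.
\]
The sets $T_i$ may overlap outside the core, and may even coincide.  A set of
goods \emph{contains} the star if it contains every $T_i$.

In this section the thresholds are fixed, and we rescale so that $u_i=1$ for
all $i$.  The first lemma finds a star when many goods cannot be added to a
bundle.

\begin{lemma}\label{lem:star}
Let $B$ be a set with $v_i(B)<1+\delta$ for all $i$, and let $\Gamma$ be a set
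of at least $N$ goods outside $B$.  Suppose that each agent values at most $2K$
goods of $\Gamma$ at $\delta$ or more, and that for each $g\in\Gamma$ some agent
values $B+g$ at $1+3\delta$ or more.  Then there is a star of order $C$ whose
core lies in $B$ and each of whose sets lies in $B+g$ for some $g\in\Gamma$.
\end{lemma}

\begin{proof}
For $S\subseteq B$ and $g\in\Gamma$, define
\[
  F_{i,g}(S)=\max\{v_i((S\cup G)+g):G\subseteq B,\ |G|\le K\}.
\]
This function is monotone, and for $z\in B$ we have
\begin{equation}\label{eq:lipschitz}
  F_{i,g}(S+z)\le F_{i,g}(S)+\min\{v_i(z),\delta\}.
\end{equation}
For the bound $\delta$, let $G$ attain the maximum for $S+z$.  If $G+z$ has
$K+1$ goods, delete its least valuable one, at a cost of at most
$v_i(B)/(K+1)\le\delta$.

If $F_{i,g}(S)\ge1+2\delta$, then $v_i(g)>\delta$.  Consequently, if each of
$2KC$ goods $g$ is assigned an agent satisfying this inequality, then at least
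$C$ distinct agents occur.

Call $g$ \emph{quick} if $F_{i,g}(\varnothing)\ge1+2\delta$ for some $i$.  For
such a good, choose an inclusion-minimal set $T\subseteq B+g$ of at most $K+1$
goods that some agent values at $1+2\delta$ or more.  By minimality, $T$ is
admissible.  If there are $2KC$ quick goods, these sets give a star of order
$C$ with empty core.  So assume that at least $4KCQ$ goods are not quick, and
consider only these goods from now on.

Build a random set $S\subseteq B$ in $Q$ rounds, starting from
$S=\varnothing$.  In each round, go through $B\setminus S$ in a fixed order and
add each good independently with probability $p=\delta/(8C)$.  Agent $i$
becomes \emph{$g$-marked} at the first moment when $F_{i,g}(S)\ge1+2\delta$.  By
\eqref{eq:lipschitz}, $F_{i,g}(S)\le1+3\delta$ at that moment.  Order the
$g$-marked agents by marking time, breaking ties by index.  Call $g$
\emph{regular} if
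\begin{enumerate}
\item[(i)] some agent becomes $g$-marked, and
\item[(ii)] each of the first $C$ such agents values the goods added between her
marking and the end of that round at $\delta$ or less.
\end{enumerate}
Let $v_i(B+g)\ge1+3\delta$.  After the last round,
$\mathbb E\,v_i(B\setminus S)\le2(1-p)^Q\le\delta/4$, so by Markov's inequality
(i) fails with probability at most $1/4$.  Given the history up to the marking
of the $k$th agent, her expected value for the goods added in the rest of the
round is at most $2p$.  Hence (ii) fails with probability at most
$2pC/\delta=1/4$.  We may therefore fix an outcome with at least $2KCQ$ regular
goods.

Let $g$ be regular, and consider the round in which the first agent becomes
$g$-marked.  Suppose that the number of $g$-marked agents reaches $C$ during
this round, and stop at the first such moment.  Agents marked earlier have
$F_{i,g}(S)\le1+4\delta$ by (ii) and \eqref{eq:lipschitz}.  Agents marked at
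this moment have $F_{i,g}(S)\le1+3\delta$, and all others have
$F_{i,g}(S)<1+2\delta$.  Thus every set $(S\cup G)+g$ with $G\subseteq B$ and
$|G|\le K$ is safe.  The maximizing sets of $C$ marked agents form a star with
core $S$.

We may now assume that this happens for no regular good.  The same bounds show
that, at the end of the round associated with a regular $g$,
\[
  1+2\delta\le\max_iF_{i,g}(S)\le1+4\delta.
\]
Some round is associated with at least $2KC$ regular goods.  Let $S$ be the set
at the end of that round, and for each of these goods take a maximizing agent
and her maximizing set.  These sets are safe, and at least $C$ distinct agents
occur.  This gives a star with core $S$.
\end{proof}

The second lemma spreads one bundle over $M$ others.  If it fails, it finds a
star that uses only a small part of that bundle.  We need the Chernoff bounds
for a sum $Y$ of independent random variables in $[0,\eta]$:
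\[
  \Pr(Y\ge2\mu)\le e^{-\mu/(3\eta)}\ \text{ if }\mathbb EY\le\mu,
  \qquad
  \Pr(Y\le\mu/2)\le e^{-\mu/(8\eta)}\ \text{ if }\mathbb EY\ge\mu.
\]

\begin{lemma}[Spreading]\label{lem:spread}
Let $S,H_1,\ldots,H_M$ be pairwise disjoint safe sets, and let
$a_1,\ldots,a_M$ be agents, not necessarily distinct.  At least one of the
following holds.
\begin{enumerate}
\item[(a)] There are disjoint sets $S_1,\ldots,S_M\subseteq S$, covering all but
at most $L$ goods of $S$, with $v_i(H_j\cup S_j)\le\alpha+\sigma$ for all $i,j$.
\item[(b)] For some $j$ there is a set $E\subseteq S$ with
$v_{a_j}(E)\le\delta/2$ such that $H_j\cup E$ contains a star of order $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_j=\{i:v_i(H_j)\ge1+\delta\}$.  If $|A_j|\ge C$, then (b) holds with
$E=\varnothing$, taking $H_j$ as the core and as every set of the star.  Assume
that $|A_j|<C$ for all $j$.

We distribute $S$ at random, starting with all $S_j$ empty.  Initially the
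agents of $A_j\cup\{a_j\}$ \emph{watch} $j$.  Whenever an agent starts to watch
an index, including at the beginning, we discard all unprocessed goods of $S$
that are big for her.  There are at most $2/\eta$ of these.  Process the
remaining goods one at a time.  For the current good $z$, choose a uniformly
random label $j\in\{1,\ldots,M\}$.  If some agent $w$ who is not watching $j$ has
\[
  v_w((H_j\cup S_j)+z)\ge1+4\delta,
\]
then one such agent starts to watch $j$, and $z$ is put aside as her
\emph{witness} for $j$.  Otherwise, add $z$ to $S_j$.  Stop when no goods remain
or when some index has $N'$ witnesses.

Condition on the history up to the moment when an agent starts to watch $j$.
The goods added to $S_j$ afterwards are not big for her, and each unprocessed
good independently has label $j$ with probability $1/M$.  Since
$2/M\le\sigma/2$, these later additions are worth more than $\sigma$ to her with
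probability at most $e^{-\sigma/(6\eta)}\le e^{-5/\delta}$.  Each index has at
most $C+N'$ watchers, and $M(C+N')e^{-5/\delta}<1$.  Fix an outcome in which
every watcher values the later additions at $\sigma$ or less.  Then, for
every $j$:
\begin{itemize}
\item if $i\in A_j$, then $v_i(H_j\cup S_j)\le\alpha+\sigma$ and no good of
$S_j$ is big for $i$;
\item if $i\notin A_j$, then $v_i(H_j\cup S_j)\le1+4\delta+\sigma\le\beta$.
\end{itemize}
If no goods remain, then (a) holds, since at most $M(C+N')(1+2/\eta)=L$ goods
were discarded or put aside.

Otherwise, some $j$ has witnesses $z_1,\ldots,z_{N'}$ belonging to distinct
agents $w_1,\ldots,w_{N'}$.  Obtain $B$ from $H_j\cup S_j$ by deleting each good
independently with probability $\delta/8$.  Agent $w_k$ loses at most $\delta/4$
in expectation, so she loses more than $\delta$ with probability at most $1/4$.
Hence, with probability at least $1/2$,
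\begin{equation}\label{eq:witness}
  v_{w_k}(B+z_k)\ge1+3\delta
\end{equation}
holds for at least $N'/2$ indices $k$.

Next suppose that $v_i(H_j\cup S_j)>\alpha-\sigma$.  Then $i\in A_j$, and the
goods of this set that are not big for $i$ are worth at least
$\alpha-\sigma-\beta\ge\delta/2$ to her.  Her expected loss on these goods is at
least $\delta^2/16=4\sigma$.  She therefore loses less than $2\sigma$ with
probability at most $e^{-16/\delta}$.  As $Ce^{-16/\delta}<1/2$, we can fix $B$
so that \eqref{eq:witness} holds for at least $N'/2$ indices and
$v_i(B)\le\alpha-\sigma$ for all $i$.  By the two properties listed above, $B$ is
safe.

Let $A=\{i:v_i(B)\ge1+\delta\}$.  If $|A|\ge C$, then $B$ contains a star of
order $C$, and (b) holds with $E=S_j$.  Otherwise, let $\Gamma$ consist of the
witnesses $z_k$ that satisfy \eqref{eq:witness}, have $w_k\notin A$, and are not
big for any agent of $A$.  Then
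\[
  |\Gamma|\ge N'/2-C(1+2/\eta)\ge N.
\]
Since $\Gamma$ lies in the safe set $S$, each agent values at most $K$ of its
goods at $\delta$ or more.  Apply Lemma~\ref{lem:star} to the instance consisting
of the agents outside $A$.  For every $g\in\Gamma$, the set $B+g$ is safe for the
agents of $A$, because $g$ is not big for them and $\eta\le\sigma$.  The
resulting star is therefore a star in the whole instance.  Let $E$ consist of
$S_j$ and the at most $C$ witnesses used by the star.  Agent $a_j$ watched $j$
from the beginning, so
\[
  v_{a_j}(E)\le\sigma+C\eta\le\delta/2.\qedhere
\]
\end{proof}

\section{The Completion Theorem}

The thresholds now vary.  Call a threshold vector $u$ \emph{final} if there is a
partial allocation $Y$ with at most $L+MN+4C(K+1)$ unallocated goods such that
\[
  v_i(Y_i)\ge u_i
  \quad\text{and}\quad
  v_i(Y_j\setminus\{g\})\le(1+8\delta)u_i
  \qquad\text{for all $i,j$ and all $g\in Y_j$}.
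\]
Call $u$ \emph{starred} if some state with thresholds $u$ has a star of order
$C-1$ in its pool.  Write $u'\succ u$ if $u'\ge u$ coordinatewise and
$u_i'\ge(1+\delta/2)u_i$ for some $i$.  We will move up through starred vectors
until we reach a final one.

To apply Lemma~\ref{lem:star}, we first make sure that no agent finds many goods
of the pool valuable.

\begin{lemma}\label{lem:clean}
Let $X$ be a state with thresholds $u$, let $P$ be a subset of its pool, and let
$k\ge1$.  The goods of $P\cup X_1\cup\cdots\cup X_n$ can be partitioned into
\begin{itemize}
\item the bundles of a state with thresholds $u'\ge u$;
\item admissible sets $T_i$, one for each agent in a set $I$ of at most $k$
agents, with $|T_i|\le K$ and $v_i(T_i)\ge\lambda u_i'$;
\item a set $P'$ in which each agent $i$ values fewer than $K$ goods at
$\delta u_i'$ or more.
\end{itemize}
If $|I|<k$, then $u_i'=u_i$ for all $i\notin I$, and $|P\setminus P'|\le2kK$.
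\end{lemma}

\begin{proof}
Start with $I=\varnothing$, $u'=u$ and $P'=P$.  Suppose some $T\subseteq P'$ with
$|T|\le K$ has $v_i(T)>\beta u_i'$ for some $i$.  Choose $T$ inclusion-minimal
among all such sets, so that $T$ is admissible, and let $i$ be a corresponding
agent.  Remove $T$ from $P'$ and proceed as follows.
\begin{itemize}
\item If $i\notin I$ and $|I|<k$, add $i$ to $I$ and put $T_i=T$.
\item If $i\notin I$ and $|I|=k$, agent $i$ takes $T$ as her bundle.
\item If $i\in I$, agent $i$ takes $T_i$ as her bundle, and $T$ becomes the new
$T_i$.
\end{itemize}
In the last two cases, her old bundle goes to $P'$ and $u_i'$ is multiplied by
$\lambda$.  Since $\beta\ge\lambda^2$, the first two properties in the statement
are maintained.  The thresholds are bounded by the total values, so the process
ends.  The third property then follows from $K\delta>\beta$.  If $|I|<k$ at the
end, the second case never occurred.  Then only agents of $I$ changed thresholds
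or bundles, and every good of $P\setminus P'$ lies in a set $T_i$ or in a new
bundle of at most $K$ goods held by an agent of $I$.
\end{proof}

\subsection{Arrangements}

An \emph{arrangement} has $n+1$ \emph{houses}, numbered $0,1,\ldots,n$.  It is
built from a state $X$ with thresholds $u$.  Each house $j\ge1$ contains a set
$H_j$, initially $X_j$, and this set is its only \emph{version}.  House $0$, the
\emph{center}, has a core and one or more versions containing the core.  We
start it in one of two ways.  Either its core and its only version are empty, or
its core and versions are the core and the sets of a star of order $M$ in the
pool.

There is also a \emph{supply} of pool goods, disjoint from the center.  We
require that each agent $i$ values at most $2K$ goods of the supply at
$\delta u_i$ or more, and that at most $2C(K+1)$ goods of the pool lie outside
both the supply and the center.

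The value of a house to an agent is her value for its best version.  Agent $i$
initially occupies house $i$ and has \emph{score} $s_i=u_i$.  One house is always
vacant, initially the center.  Some agents also have a \emph{fallback} house, and
these agents are called \emph{linked}.  If the center comes from a star, its $M$
agents start with the center as their fallback.  No other agent is linked at the
start.  We allow two operations.

\begin{description}
\item[Move] If agent $i$ values the vacant house at $\lambda s_i$ or more, she
may move into it.  Her score is multiplied by $\lambda$.  The house she leaves
becomes her fallback, replacing any earlier one.
\item[Add] Let $z$ be a good of the supply such that $v_i(V+z)<(1+3\delta)s_i$
for every agent $i$ and every version $V$ of the vacant house.  Then $z$ may be
taken from the supply and added to all versions of that house.  If the house is
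the center, $z$ also joins the core.
\end{description}

Values of houses never decrease, and each agent $i$ values the house she occupies
at $s_i$ or more.  Hence every sequence of operations is finite.  Put
\[
  \bar u_i=\max\{u_i,\ s_i/\lambda^2\},
\]
so that $u\le\bar u\le s$.  Call a house \emph{free} if it is vacant or occupied
by a linked agent.  A free house remains free.  In particular, the center is
always free, and the number of other free houses equals the number of linked
agents.

\begin{lemma}\label{lem:free}
With respect to $\bar u$, every version of every house is admissible and the
core of the center is safe.  For every free house $h$, the agents can be assigned
to the other $n$ houses so that each agent $i$ values her house at $\bar u_i$ or
more.  If $h\ne0$, the agent $a$ assigned to the center values it at
$\lambda\bar u_a$ or more.
\end{lemma}

\begin{proof}
The first statement holds initially, and $\bar u$ never decreases.  After an
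addition, each changed version is worth at most
$(1+3\delta)\lambda^2\bar u_i\le\beta\bar u_i$ to each agent $i$, so it is safe.

For each linked agent, draw an arrow from the house she occupies to her fallback.
We claim that the arrows lead from every free house to the vacant house.  This is
true initially.  A move from $h'$ to the vacant house $h''$ deletes the arrow out
of $h'$, if any, and creates the arrow $h''\to h'$.  An old path to $h''$ either
passes through $h'$ or can be extended to $h'$, which proves the claim.  To
vacate $h$, send each agent along the path from $h$ to her fallback.

An agent $i$ who has moved has $s_i\ge\lambda u_i$, and hence
$s_i\ge\lambda\bar u_i$.  She values her fallback at least $s_i/\lambda\ge\bar u_i$.
A linked agent $i$ who has not moved belongs to the initial star.  Her fallback is
the center, which she values at least $\lambda u_i=\lambda\bar u_i$.  This proves
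the second statement.

For the third, it remains to consider an agent $a$ who has moved.  If she occupies
the center, she values it at least $s_a\ge\lambda\bar u_a$.  If the center is her
fallback, she has moved both into and out of it.  Then $\bar u_a=s_a/\lambda^2$,
and she values the center at least $s_a/\lambda=\lambda\bar u_a$.
\end{proof}

\begin{lemma}\label{lem:round}
Suppose that an arrangement built from a state with thresholds $u$ has at least
$M$ linked agents.  Then some $u'\ge u$ is final, or some $u'\succ u$ is starred.
\end{lemma}

\begin{proof}
Perform operations until none is possible.  At least one move has been made since
the arrangement was built.  Otherwise the center would still be vacant, and an
agent of the initial star could move into it.  Thus $s\succ u$.

Suppose first that at least $MN$ goods remain in the supply.  The vacant house has
at most $M$ versions.  So for some version $B$ there are $N$ goods $g$ of the
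supply, each satisfying $v_i(B+g)\ge(1+3\delta)s_i$ for some $i$.  Since no move is
possible, $v_i(B)<\lambda s_i$ for all $i$.  Give every agent her best version of
the house she occupies.  This is a state with thresholds $s$, and its pool contains
$B$ and the supply.  By Lemma~\ref{lem:star}, $s$ is starred.

Now suppose that fewer than $MN$ goods remain, and work with the thresholds
$\bar u$.  Relabel so that houses $1,\ldots,M$ are free, and let $S$ be the core of
the center.  At most $MN+3C(K+1)$ goods lie outside $S\cup H_1\cup\cdots\cup H_n$.
If $|H_j|\le K+1$ for some $j\le M$, vacate house $j$ using Lemma~\ref{lem:free}
and give every agent her best version of her house.  This shows that $\bar u$ is
final.

Otherwise $H_1,\ldots,H_M$ are safe.  Let $a_j$ be the agent assigned to the center
when house $j$ is vacated, and apply Lemma~\ref{lem:spread}.  In case (a), vacate
the center and add $S_j$ to $H_j$ for each $j\le M$.  Again $\bar u$ is final.  In
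case (b), vacate house $j$, give every agent her best version of her house, and
remove $E$ from the bundle of $a_j$.  She keeps value at least
$(1+\delta/2)\bar u_{a_j}$, and we raise her threshold to this number.  The pool of
the resulting state contains $H_j\cup E$.  After omitting $a_j$ from the star in
that set, we still have a star of order $C-1$.
\end{proof}

It remains to obtain $M$ linked agents, either from a star or from spares.

\begin{lemma}\label{lem:continue}
If $u$ is starred, then some $u'\ge u$ is final, or some $u'\succ u$ is starred.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:clean} with $k=M$ to the goods of the pool outside the given
star.  If $|I|=M$, the sets $T_i$ from that lemma form a star of order $M$ with empty
core.  Use it as the center, and let the supply consist of $P'$ and the core of the
old star.  That core is safe, so it contains at most $K$ goods that a given agent
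values at $\delta$ times her threshold or more.

If $|I|<M$, then at least $C-1-(M-1)=M$ agents of the old star have unchanged
thresholds.  Use the star formed by $M$ of them as the center, and use $P'$ as the
supply.

In both cases at most $MK+C(K+1)\le2C(K+1)$ goods of the pool are left out.  We
obtain an arrangement with $M$ linked agents, and Lemma~\ref{lem:round} applies.
\end{proof}

\begin{lemma}\label{lem:start}
Suppose that the pool of a state with thresholds $u$ contains pairwise disjoint sets
$Z_t$ for $D$ distinct agents $t$, with $v_t(Z_t)\ge\lambda u_t$.  Then some
$u'\ge u$ is final or starred.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:clean} with $k=C$ to the whole pool.  If $|I|=C$, the sets $T_i$
form a star and we are done.  Otherwise, at least $D-C-2CK>M+MN$ of the sets $Z_t$
lie in $P'$ and belong to agents with unchanged thresholds.  Keep only these sets.
Build an arrangement with empty center and supply $P'$.

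We assign the sets $Z_t$ to houses as we go, and add a good of $Z_t$ only to the house
to which $Z_t$ is assigned.  A set is \emph{finished} once all its goods have been
added.  While fewer than $M$ agents are linked, take the first applicable step below.
\begin{enumerate}
\item Make a move, if one is possible.
\item Add a good from a set assigned to the vacant house, if this is possible.  If this
finishes $Z_t$ and $t$ is not linked, let $t$ move into that house at once.  She can do
so because her score is still $u_t$.
\item If $N$ unfinished sets are assigned to the vacant house, stop.
\item Assign a new set to the vacant house.
\end{enumerate}
The owner of each finished set is linked, so fewer than $M$ sets are finished.  At most
$M$ houses are free, and each has at most $N$ unfinished sets assigned to it.  Hence a
new set is always available in step~(4).

If we stop in step~(3), then no move is possible and $N$ goods of the supply cannot be
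added to the only version of the vacant house.  As in the proof of
Lemma~\ref{lem:round}, Lemma~\ref{lem:star} shows that $s$ is starred.  Otherwise $M$
agents become linked, and Lemma~\ref{lem:round} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completion}]
Put $u_i=v_i(X_i)/\lambda$.  Since $X$ is \efx, every proper subset of a bundle is worth
at most $\lambda u_i$ to agent $i$.  If $|X_j|>K+1$, removing her least valuable good
shows that
\[
  v_i(X_j)\le\Bigl(1+\frac1{K+1}\Bigr)\lambda u_i\le\beta u_i.
\]
Thus $X$ is a state with thresholds $u$, and its spares satisfy the hypothesis of
Lemma~\ref{lem:start}.  So some $u'\ge u$ is final or starred.

The coordinates of a starred vector are bounded by the agents' total values, so there is
no infinite chain of starred vectors under $\succ$.  Repeated use of
Lemma~\ref{lem:continue} therefore gives a final vector $u'\ge u$.  The corresponding
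allocation $Y$ leaves $O(\delta^{-12})$ goods unallocated.  It is
$(1-\varepsilon)$-\efx{} because $8\delta\le\varepsilon$, and
$v_i(Y_i)\ge u_i\ge(1-\varepsilon)v_i(X_i)$ for every $i$.
\end{proof}

\section{Tightness}

Feldman, Mauras and Ponitka \cite{FMP} showed that $(1-\varepsilon)$-\efx{} allocations
cannot guarantee more than a $1/(2-\varepsilon)$ fraction of the maximum Nash welfare,
however many goods are donated.  The welfare factor in Theorem~\ref{thm:main} is thus
within $O(\varepsilon)$ of the best possible.

Theorem~\ref{thm:completion} is false without spares.  To show this, we realize the
extremal graph of \cite{CGMMM} for the bound $R(d)\ge d$ by additive valuations.

\begin{theorem}\label{thm:barrier}
Let $d\ge2$, $n=2d^2$ and $0\le\varepsilon<1/4$.  There is an additive instance with $n$
agents and a partial \efx{} allocation $X$ such that every $(1-\varepsilon)$-\efx{}
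allocation $Y$ with $v_i(Y_i)>\frac23v_i(X_i)$ for all $i$ leaves $d=\sqrt{n/2}$ goods
unallocated.
\end{theorem}

\begin{proof}
Take classes $V_i=\{i\}\times\Z_d$ for $1\le i\le d$.  Draw an edge from $(i,x)$ to
$(j,x)$ if $i<j$, and to $(j,x+1)$ if $i\ge j$.  There are no loops, and every vertex has
an in-neighbor in every class, including its own.  No directed cycle has its vertices in
distinct classes.  Indeed, along such a cycle the class index would decrease between $1$
and $d-1$ times, so the second coordinate could not return to its starting value.

There is a good $g_i$ for each class.  Each vertex $p\in V_i$ has three goods
$a_p,b_p,c_p$ and two agents $y_p,w_p$.  Their nonzero values are
\begin{gather*}
  v_{y_p}(a_p)=v_{y_p}(b_p)=1,\qquad v_{y_p}(c_p)=3,\\
  v_{w_p}(c_p)=3,\qquad v_{w_p}(g_i)=2,\qquad
  v_{w_p}(a_q)=2\ \text{ for every edge }p\to q.
\end{gather*}
In $X$, agent $y_p$ holds $\{a_p,b_p\}$ and $w_p$ holds $\{c_p\}$.  Nobody envies a single
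good $a_q$ or $b_q$, so $X$ is \efx.

Let $Y$ be as in the statement, and let $U$ be the set of vertices $p$ for which $y_p$ does
not hold both $a_p$ and $b_p$.  For $p\in U$, agent $y_p$ must hold $c_p$.  Then $w_p$ must
hold two goods of value $2$.  At least one of them is a good $a_q$ with $p\to q$, and
necessarily $q\in U$.  Only $|U|$ such goods are available, so each of these agents $w_p$
holds exactly one, together with the good $g_i$ of her class.  Hence the vertices of $U$ lie
in distinct classes, and each has an out-neighbor in $U$.  This forces $U=\varnothing$.

It follows that every $y_p$ holds $a_p$ and $b_p$, and therefore every $w_p$ holds $c_p$.
Suppose that $g_i$ is allocated.  If some $w_q$ holds it, then $y_q$ has value $2$ and values
the bundle of $w_q$ without $g_i$ at $3$.  If some $y_q$ holds it, choose $p\in V_i$ with
$p\to q$.  Then $w_p$ has value $3$ and values the bundle of $y_q$ without $b_q$ at $4$.  Both
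cases contradict $\varepsilon<1/4$.
\end{proof}

\section{Other EFX Applications}

\begin{itemize}
\item \textbf{Few valuation types.}
For agents with $q$ distinct additive valuations, the best previous bound on the number of
unallocated goods under $(1-\varepsilon)$-\efx{} was $O(\sqrt{q/\varepsilon})$
\cite{PMN,Siv}.  Theorem~\ref{thm:main} gives a bound independent of $q$.

\item \textbf{Complete allocations.}
Allocate the goods left by Theorem~\ref{thm:main} with the envy-cycle procedure.  No agent's
value decreases, and only $O(\varepsilon^{-12})$ bundles receive a good.  The result is a
complete allocation with Nash welfare at least $\frac{1-\varepsilon}2\NW(X^\star)$ in which
every agent is $(1-\varepsilon)$-\efx{} toward all bundles outside one fixed set of
$O(\varepsilon^{-12})$ bundles.  Each of these exceptional bundles is unenvied once the last
good added to it is removed.
\end{itemize}

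We do not know whether the donated goods in Theorem~\ref{thm:main} can also be made unenvied.
A bound independent of $\varepsilon$ would give exact \efx{} with constant charity, by letting
$\varepsilon$ tend to zero.  For exact \efx, even a bound of $o(n)$ remains open.

\end{document}
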